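\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Definition}{Definition}
\newtheorem{Remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\slope}{\operatorname{slope}}

\title[Gibbs states and the anisotropic KPZ signature]{Gibbs stationary states and the anisotropic KPZ signature of driven interfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

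\begin{document}

\begin{abstract}
We consider continuous-time growth of Lipschitz height functions, with pushing of unbounded range allowed, and ask what follows from the stationary measures being Gibbs. In the absence of phase coexistence, we prove that the speed $v$ solves a linear second-order equation whose coefficients are the second derivatives of the surface tension. In dimension $2+1$ this gives $\det D^2v\le0$, Wolf's signature of the anisotropic KPZ class. In higher dimension $v$ is affine wherever the surface tension is smooth and non-degenerate. No integrability, attractiveness or hydrodynamic limit is assumed. We also prove that the driven cube-stacking model, the standard example of isotropic growth, has no non-frozen translation invariant stationary state of Gibbs type. This confirms a prediction of Borodin and Toninelli.
\end{abstract}
\maketitle

\section{Introduction}

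A randomly growing two-dimensional interface of slope $\rho$ advances with some speed $v(\rho)$. Wolf \cite{Wolf} predicted that the Hessian of $v$ decides the universality class: fluctuations should grow like a power if $\det D^2v>0$ (isotropic KPZ) and logarithmically if $\det D^2v\le 0$ (anisotropic KPZ). Stationary states are known explicitly for a handful of models \cite{PS,BF,Ton,CT,BB,ChT}, and they are Gibbs measures. The speeds computed in \cite{PS,BF,CFT,ChT} all have $\det D^2v<0$, but each time the sign comes from a calculation special to the model. On the isotropic side the standard example is cube stacking \cite{TFW}, whose stationary states are not known; see \cite{Ticm} for a review. Two questions arise. Does the Gibbs property by itself force the sign? Can the stationary states of cube stacking be Gibbs?

The processes we study act on integer-valued Lipschitz height functions in dimension $d\ge2$. A clock of bounded rate raises or lowers the interface at one place, and the move may drag along an arbitrarily large set of sites at which the Lipschitz constraint is saturated. The dynamics of Borodin--Ferrari \cite{BF}, the $q$-Whittaker dynamics \cite{CT} and the six-vertex dynamics \cite{BB} are of this form.

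Our first result, Theorem \ref{th:main}, answers the first question. Suppose that the stationary measures on the torus are Gibbs for a continuous potential without phase coexistence, and that the mean evaporation rate is finite. If $\sigma$ is the surface tension, then for $d=2$
$$
\partial_1^2(v\,\sigma_{22})+\partial_2^2(v\,\sigma_{11})-2\partial_1\partial_2(v\,\sigma_{12})=0
$$
in the sense of distributions, with no smoothness required of $v$ or $\sigma$. Hence $\det D^2v\le0$ wherever $v$ is $C^2$. For $d\ge3$ there is one such equation for each plane of directions. Our second result, Theorem \ref{th:cube}, answers the second question in the negative. It holds for every $d\ge2$, every non-zero drive and every translation invariant summable interaction, with no assumption on phase coexistence.

The closest earlier work is by Borodin and Toninelli \cite{BT}, and it is entirely macroscopic. They assume a hydrodynamic equation $\partial_th=v(\nabla h)$ that preserves solutions of the Euler--Lagrange equation of $\sigma$, with $v$ and $\sigma$ of class $C^2$ and $D^2\sigma>0$. They deduce $\det D^2v\le 0$ and, for dimers, harmonicity of $v$ in a natural complex coordinate. The passage from Gibbs stationarity to their assumption is motivated there but not proved. They also suggest, as an open problem, that the stationary states of cube stacking are not Gibbs. Non-Gibbsianness of irreversible stationary states is believed to be common, but has been established in few cases \cite{LS,EFS}.

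Our starting point is the proof by Corwin and Toninelli \cite{CT} that the $q$-Whittaker measure is stationary. They write stationarity as an equality $S_1=S_2$ between the total exit rate and the total weighted entrance rate. This equality holds at every configuration of every sector of the torus, and they verify it by showing that $S_1-S_2$ is unchanged by an elementary move. We use the idea in the opposite direction: a stationary Gibbs measure must keep this balance even at very atypical configurations. For Theorem \ref{th:cube} we evaluate $S_1-S_2$ on three almost frozen shapes. For Theorem \ref{th:main} we use the balance in its integrated form, the decrease of relative entropy, on macroscopically curved interfaces.

Several other ideas are borrowed. Comparison with local equilibrium through relative entropy goes back to Yau \cite{Yau}. That entropy ties macroscopic fluxes to thermodynamics is the content of the Onsager relations of T\'oth and Valk\'o \cite{TV}, for one-dimensional systems with several conservation laws. Our treatment of a non-smooth $\sigma$ resembles the mollification argument of \cite{CET}. The main additional difficulty is that the growth rate at a site is unbounded, and Lemma \ref{lem:env} is designed to handle it.

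We prove nothing about fluctuation exponents, so Wolf's conjecture itself remains open. We do not treat discrete-time dynamics such as domino shuffling.

\subsubsection*{Outline} Section \ref{sec:space} describes the height functions and their equilibrium states. Section \ref{sec:dyn} defines the dynamics and controls the long pushes. The equation for the speed is proved in Section \ref{sec:speed}. Section \ref{sec:cube}, on cube stacking, uses only the notation of Section \ref{sec:heights}.

\section{State space and Gibbs measures}\label{sec:space}

\subsection{Height functions}\label{sec:heights}
Let $d\ge2$, and let $V\supset\Z^d$ be a locally finite $\Z^d$-periodic subset of $\R^d$. Fix a $\Z^d$-invariant function $\ell:V\times V\to\Z$ that vanishes on the diagonal and satisfies the triangle inequality. A \emph{height function} is a map $h:V\to\Z$ with
$$h(y)-h(x)\le\ell(x,y)\qquad(x,y\in V).$$
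Note that $|\ell(x,y)|\le C(1+|x-y|)$. Dimer models on periodic planar bipartite graphs and the six-vertex model are examples, with $V$ the set of faces.

Let $\Omega$ be the space of height functions modulo constants, with the product topology, and let $\tau_xh=h(x+\cdot)$ for $x\in\Z^d$. Recording the increments in each unit cell makes $\Omega$ a subshift on a finite alphabet. The set of slopes is
$$\cP=\{\rho\in\R^d:\rho\cdot k\le\ell(0,k)\text{ for all }k\in\Z^d\}.$$
If $\cP$ contains the ball of radius $\kappa$ around $\rho$, then
\begin{equation}\label{eq:slack}
\ell(x,y)\ge\rho\cdot(y-x)+\kappa|y-x|-C .
\end{equation}

Let $\mathcal M$ be the set of translation invariant probability measures on $\Omega$, and put $\slope(\mu)_i=\mu(h(e_i)-h(0))$. If $\mu$ is ergodic with slope $\rho$, the ergodic theorem and the Lipschitz bound give
\begin{equation}\label{eq:lln}
h(y)-h(0)=\rho\cdot y+o(|y|)\qquad\mu\text{-almost surely}.
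\end{equation}
For $\rho_N\in N^{-1}\Z^d$, the \emph{sector} $\Omega_N\subset\Omega$ of slope $\rho_N$ is the finite set of $h$ with $h(x+Nk)=h(x)+N\rho_N\cdot k$ for all $k\in\Z^d$. We write $\T_N=\Z^d/N\Z^d$ and $\T=\R^d/\Z^d$.

\subsection{Free energy and equilibrium states}
Fix a continuous potential $U:\Omega\to\R$. For $h\in\Omega_N$, a probability measure $\nu$ on $\Omega_N$, and $\mu\in\mathcal M$, set
$$
H_N(h)=\sum_{x\in\T_N}U(\tau_xh),\qquad \cF_N(\nu)=\nu(H_N)-\operatorname{Ent}(\nu),\qquad \cF(\mu)=\mu(U)-s(\mu).
$$
Here $\operatorname{Ent}$ is Shannon entropy and $s$ is specific entropy. The functional $\cF$ is affine and lower semicontinuous. The surface tension is the convex function
$$\sigma(\rho)=\inf\{\cF(\mu):\mu\in\mathcal M,\ \slope(\mu)=\rho\},$$
and minimizers are called equilibrium states. We work on an open subset $\cO$ of the interior of $\cP$ on which phases do not coexist:
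\begin{itemize}
\item[(P)] Each $\rho\in\cO$ has exactly one equilibrium state $\mu_\rho$, and it is ergodic.
\end{itemize}
Mixtures of distinct measures are not ergodic, so (P) makes $\sigma$ strictly convex on $\cO$. For every periodic planar bipartite dimer model, (P) holds in the whole interior of $\cP$ \cite{Sheffield,KOS}.

The next lemma is a version of the variational principle of \cite{CKP,Sheffield}.

\begin{Lemma}\label{lem:var}
Let $\rho_N\to\rho\in\cO$.

(a) Let $u\in C^\infty(\T)$ be such that $p=\rho+\nabla u$ takes values in $\cO$. There are probability measures $\nu_N$ on $\Omega_N$ with $\cF_N(\nu_N)\le N^d\int\sigma(p)\,dx+o(N^d)$, carried by configurations such that, uniformly,
$$h(y)=\rho_N\cdot y+Nu(y/N)+\mathrm{const}+o(N).$$

(b) For any probability measures $\nu_N$ on $\Omega_N$, along a subsequence $N^{-d}\sum_{x\in\T_N}\delta_{x/N}\otimes\tau_x\nu_N$ converges weakly to $dx\,\mu_x(dh)$, with $\mu_x\in\mathcal M$ and
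$$\int\cF(\mu_x)\,dx\le\liminf N^{-d}\cF_N(\nu_N).$$
\end{Lemma}
We call $(\mu_x)$ the \emph{local limit} of $\nu_N$.

\begin{proof}
(a) Cut $\T$ into $n^d$ cubes and shrink each by the factor $1-\delta$. Consider one of them, with corresponding lattice box $D$, and let $p'$ be the value of $p$ at its center. Apply \eqref{eq:lln}, the ergodic theorem and the Shannon--McMillan theorem to $\mu_{p'}$. This gives $\exp(|D|s(\mu_{p'})+o(N^d))$ patterns on $D$ that stay within $o(N)$ of a plane of slope $p'$ and have energy $|D|\mu_{p'}(U)+o(N^d)$.

Choose one such pattern in each box, and match it to the target profile at the center. It differs from the target by $O(N/n^2)$, while distinct boxes are at distance at least $\delta N/n$. By \eqref{eq:slack} the constraints between boxes hold once $n\ge C/\delta$. Extend periodically, and then to all of $V$ by $h(y)=\min_x(h(x)+\ell(x,y))$, the minimum running over the boxes. The result is within $O(N/n)$ of the target, and the corridors carry energy $O(\delta N^d)$. Take the uniform measure on these configurations, and let $N\to\infty$, $n\to\infty$, $\delta\to0$ along a diagonal.

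(b) The limit exists by compactness, and the $\mu_x$ are translation invariant because a lattice shift moves $x/N$ by $o(1)$. The energy converges by continuity of $U$. Let $\operatorname{Ent}_k$ be the entropy of the marginal on a box of side $k$. Subadditivity, averaged over the shifts of a tiling, gives
$$\operatorname{Ent}(\nu_N)\le k^{-d}\sum_x\operatorname{Ent}_k(\tau_x\nu_N)+o(N^d).$$
Use concavity on small macroscopic cubes, and then Lebesgue differentiation. This yields $\limsup N^{-d}\operatorname{Ent}(\nu_N)\le\int k^{-d}\operatorname{Ent}_k(\mu_x)\,dx$. Now let $k\to\infty$.
\end{proof}

For $p\in\cO$, a subgradient $\xi\in\partial\sigma(p)$ and $\mu\in\mathcal M$, define the \emph{excess}
$$
e(\mu;p,\xi)=\cF(\mu)-\sigma(p)-\xi\cdot(\slope(\mu)-p)\ge0 .
$$

\begin{Lemma}\label{lem:stab}
The map $p\mapsto\mu_p$ is continuous on $\cO$, and zero excess implies $\mu=\mu_p$. Given a compact $\cC\subset\cO$, a continuous $f$ and $\omega>0$, there is $A$ such that
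$$
|\mu(f)-\mu_p(f)|\le\omega+A\,e(\mu;p,\xi)\qquad(p\in\cC,\ \xi\in\partial\sigma(p),\ \mu\in\mathcal M).
$$
\end{Lemma}
\begin{proof}
If $p_n\to p$, every limit point of $\mu_{p_n}$ has slope $p$ and free energy at most $\sigma(p)$, so it equals $\mu_p$. If $e(\mu;p,\xi)=0$, then $(1-a)\mu_p+a\mu$ is an equilibrium state, and its slope lies in $\cO$ for small $a>0$. It is then ergodic, so $\mu=\mu_p$. The inequality follows by compactness, since $e$ is jointly lower semicontinuous.
\end{proof}

\section{Periodized growth dynamics}\label{sec:dyn}

\begin{Definition}\label{def:dyn}
A \emph{growth process} is a finite list of moves $j$. Each has a sign $s_j=\pm1$, a continuous rate $c_j:\Omega\to[0,\infty)$ and sets $A_j(h)\subset V$, such that $c_j(h)\one\{x\in A_j(h)\}$ is continuous on $\Omega$ for every $x$. There is a constant $m$ such that, whenever $c_j(h)>0$, the function $h+s_j\one_{A_j(h)}$ is a height function and every $x\in A_j(h)$ satisfies
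\begin{equation}\label{eq:tight}
h(0)-h(x)\ge\ell(x,0)-m\ \text{ if }s_j=1,\qquad h(x)-h(0)\ge\ell(0,x)-m\ \text{ if }s_j=-1 .
\end{equation}
On $\Omega_N$, the clock $(j,y)$, $y\in\T_N$, rings at rate $c_j(\tau_yh)$. It adds $s_j$ to $h$ on the union of the periodic copies of $y+A_j(\tau_yh)$.
\end{Definition}

The update is legal because suprema and infima of height functions are height functions. We write $\cL$ for the generator, and let it act also on functions of the actual heights.

\begin{Remark}
Condition \eqref{eq:tight} holds for moves of bounded size, and for any chain of pushes in which each site is forced to move by the previous one. The stacks of particles shifted in \cite{BF,CT} and the vertical jumps of \cite{BB} are such chains. The rates and the homogeneous potential of \cite{CT} are continuous, because $q^n$ and $(q;q)_n$ converge as $n\to\infty$.
\end{Remark}

The rates of deposition and evaporation at the origin, due to clocks within distance $R$, are the continuous functions
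$$
b^\pm_R(h)=\sum_{j:\,s_j=\pm1}\ \sum_{y\in\Z^d,\,|y|\le R}c_j(\tau_yh)\,\one\{-y\in A_j(\tau_yh)\}.
$$
They increase to limits $b^\pm$, which are in general unbounded. Besides (P) we assume:
\begin{itemize}
\item[(G)] For each $\rho\in\cO$ there are a sequence $N\to\infty$, slopes $\rho_N\to\rho$, and stationary probability measures $\pi_N$ on $\Omega_N$ with $\log\pi_N(h)=-H_N(h)-\log Z_N+o(N^d)$ uniformly in $h$.
\item[(I)] $\mu_\rho(b^-)<\infty$ for $\rho\in\cO$.
\end{itemize}
Assumption (I) is void for pure deposition. The \emph{speed} is
$$v(\rho)=\mu_\rho(b^+)-\mu_\rho(b^-).$$

After averaging over translations, we may assume that $\pi_N$ is translation invariant. By (G), the relative entropy of $\nu$ with respect to $\pi_N$ is $\cF_N(\nu)+\log Z_N+o(N^d)$. Relative entropy does not increase in time. So the law $\nu^s$ of the process at time $s$ satisfies, uniformly in $s$ and $\nu^0$,
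\begin{equation}\label{eq:H}
\cF_N(\nu^s)\le\cF_N(\nu^0)+o(N^d).
\end{equation}
Moreover $\pi_N$ minimizes $\cF_N$ up to $o(N^d)$. Lemma \ref{lem:var} with $u=0$ therefore gives $\cF_N(\pi_N)\le N^d\sigma(\rho)+o(N^d)$ and $\pi_N\to\mu_\rho$.

We now control the long pushes. Fix $\rho_0\in\cO$, and $\kappa>0$ such that \eqref{eq:slack} holds at $\rho_0$. We only consider sectors with $|\rho_N-\rho_0|<\kappa/2$. Put
$$
\varphi(y)=h(y)-\rho_0\cdot y,\qquad \Delta^\pm(h)=\log\sum_{y\in V}e^{\pm(\varphi(y)-\varphi(0))-\kappa|y|/2}\ \ge0 .
$$
The function $G=h(0)+\Delta^+$ is a smoothed upper envelope of the interface. Unlike $h(0)$, it has a drift that is bounded above.

\begin{Lemma}\label{lem:env}
There is $C_1$ such that $\cL e^G\le C_1e^G$ and $\cL G\le C_1$. For each $K\ge1$ there is $R=R(K)\ge K$ such that, for all $R'$ and all $N>2\max(R,R')$,
\begin{equation}\label{eq:env}
\cL\big[h(0)+(\Delta^+-K)_+\big]\le b^+_R-b^-_{R'}+C_{R'}\one\{\Delta^+>K-1\},
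\end{equation}
where $C_{R'}=C_1+\|b^+_{R'}\|_\infty+\|b^-_{R'}\|_\infty$. The same statements hold with $h$ replaced by $-h$ and the superscripts $\pm$ exchanged.
\end{Lemma}
\begin{proof}
Suppose that a deposition based at $y\in\Z^d$ raises $x$. By \eqref{eq:tight} and \eqref{eq:slack},
\begin{equation}\label{eq:push}
\varphi(x)\le\varphi(y)-\kappa|x-y|+C .
\end{equation}
In the sum $e^G=\sum_xe^{\varphi(x)-\kappa|x|/2}$, the term of $x$ is then at most $e^{C-\kappa|x-y|/2}$ times the term of $y$, and the move multiplies it by $e$. Summing over $x$, $y$ and $j$ shows that depositions increase $e^G$ at rate at most $C_1e^G$. They therefore increase $G$ at rate at most $C_1$. Evaporations decrease $G$. This proves the first claim.

By \eqref{eq:push}, a deposition based at $y$ can raise the origin only if $\Delta^+\ge\kappa|y|/2-C$. Choose $R$ so that, on $\{\Delta^+<K+1\}$, all such $y$ have $|y|\le R$. Let $\hat h=\max(h(0),G-K)$ be the function in brackets in \eqref{eq:env}.

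If $\Delta^+\le K-1$, then $\hat h=h(0)$ both before and after any move, so $\cL\hat h\le b_R^+-b^-_{R'}$. In general, evaporations do not increase $\hat h$. A deposition increases it by at most the increment of $G$, plus the increment of $h(0)$ when $\Delta^+<K+1$. Thus $\cL\hat h\le C_1+b_R^+$ everywhere, and \eqref{eq:env} follows. The last claim holds by symmetry.
\end{proof}

For $\lambda>0$ and an integer $k\ge1$, consider the local event
$$
B_k=\{|\varphi(ke_i)-\varphi(0)|>2\lambda k\text{ for some }i\}.
$$
Call $x\in\Z^d$ \emph{regular up to scale} $r_0\in(0,\infty]$ if, for every integer $0\le r\le2r_0$, at most a fraction $\lambda$ of the lattice points $z\in x+[-r,r]^d$ have $\tau_zh\in B_k$.

\begin{Lemma}\label{lem:reg}
For $\lambda$ small enough there is $C$ such that, for every $k$, regularity of the origin up to scale $r_0$ implies
\begin{equation}\label{eq:reg}
|\varphi(y)-\varphi(0)|\le Ck+\kappa|y|/4\qquad(|y|\le r_0).
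\end{equation}
\end{Lemma}
\begin{proof}
Let $\vartheta>0$ be small and $r=|y|$. If $r<k/\vartheta$, the Lipschitz bound suffices. Otherwise join $0$ to a point within $O(k)$ of $y$ by at most $dr/k$ steps $\pm ke_i$, staying in $[-r,r]^d$. Average over the translates of this path by lattice vectors in $[0,\vartheta r]^d$. Moving the endpoints costs $C\vartheta r$. For each step, the fraction of translates based at a site where $B_k$ occurs is at most $C\lambda\vartheta^{-d}$. So each step contributes at most $C\lambda\vartheta^{-d}k$ on average. The total is at most $C(\vartheta+\lambda\vartheta^{-d})r$. Choose first $\vartheta$ and then $\lambda$.
\end{proof}

Fix such a $\lambda\le\kappa/10$, so small that the closed ball $\cC$ of radius $\lambda$ around $\rho_0$ lies in $\cO$. By \eqref{eq:lln}, $\mu_p(B_k)\to0$ for each $p\in\cC$. Choose $K=K(k)\ge k$ so that the bound in \eqref{eq:reg}, if valid for all $y$, implies $\Delta^\pm\le K-1$. For a pair $\alpha=(R',k)$ put $R=R(K(k))$ and
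$$
f^+_\alpha=b^+_R-b^-_{R'},\qquad f_\alpha^-=b^+_{R'}-b^-_R,\qquad f^0_\alpha=C_{R'}\one_{B_k}.
$$

\begin{Lemma}\label{lem:v}
The speed $v$ is finite and continuous on $\cO$. It is the limit of the stationary speeds $v_N=\pi_N(\cL h(0))$. For each $\omega>0$, every point of $\cC$ has a neighborhood in $\cC$ on which, for some $\alpha$,
\begin{equation}\label{eq:alpha}
|\mu_p(f_\alpha^\pm)-v(p)|\le\omega,\qquad\mu_p(f^0_\alpha)\le\omega .
\end{equation}
\end{Lemma}
\begin{proof}
Let $\rho\in\cC$. By the Hardy--Littlewood maximal inequality and Lemma \ref{lem:reg} with $r_0=\infty$, we have $\pi_N(\Delta^\pm>K-1)\le C\pi_N(B_k)$. Functions on $\Omega_N$ have zero mean drift under $\pi_N$. Lemma \ref{lem:env} thus gives $|v_N|\le C_1$ and
$$
\mu_\rho(f^-_\alpha-Cf^0_\alpha)\le\liminf v_N\le\limsup v_N\le\mu_\rho(f^+_\alpha+Cf_\alpha^0).
$$
Let $k\to\infty$ and then $R'\to\infty$. The first inequality and (I) give $\mu_\rho(b^+)<\infty$, and then both outer terms tend to $v(\rho)$. Hence $v_N\to v(\rho)$. The two outer terms are continuous in $\rho$, enclose $v$, and converge to it at each point. So $v$ is continuous on $\cC$, and \eqref{eq:alpha} follows. The point $\rho_0\in\cO$ was arbitrary.
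\end{proof}

\section{Signature of the speed}\label{sec:speed}

For $a,b\in\R^d$, let $\sigma_{ab}=\partial_a\partial_b\sigma$. By convexity this is a locally finite measure on $\cO$. We can now state the main theorem.

\begin{Theorem}\label{th:main}
Let a growth process satisfy (P), (G) and (I). For all $a,b\in\R^d$, in the sense of distributions on $\cO$,
\begin{equation}\label{eq:main}
\partial_a^2(v\,\sigma_{bb})+\partial_b^2(v\,\sigma_{aa})-2\,\partial_a\partial_b(v\,\sigma_{ab})=0 .
\end{equation}
\end{Theorem}

\begin{Corollary}\label{cor}
(i) Neither $v$ nor $-v$ is uniformly convex on any ball in $\cO$. In particular, if $d=2$, then $\det D^2v\le0$ on every open set where $v$ is $C^2$.

(ii) On an open set where $\sigma$ is $C^\infty$ and $D^2\sigma>0$, the speed is $C^\infty$ and
$$\operatorname{tr}\big((D^2\sigma)^{-1}D^2v\big)=0.$$
There, if $d=2$, then $\det D^2v<0$ unless $D^2v=0$. If $d\ge3$, then $D^2v=0$.
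\end{Corollary}

\begin{Remark}
At liquid slopes of a dimer model, $\sigma$ is smooth and $\det D^2\sigma=\pi^2$ \cite{KOS}. Part (ii) then says that $v$ is harmonic for the metric $D^2\sigma$, which has $\partial_1\sigma+i\pi\rho_2$ as an isothermal coordinate. This is the harmonicity obtained conditionally in \cite{BT}. It thus holds for every deposition process as in Definition \ref{def:dyn} that preserves the dimer measures on tori, on any periodic planar bipartite graph. For the homogeneous $q$-Whittaker dynamics and the six-vertex dynamics, (G) is the main theorem of \cite{CT} and \cite{BB} respectively. Theorem \ref{th:main} applies to them wherever (P) and (I) hold; we do not verify these equilibrium conditions here.
\end{Remark}

\begin{proof}[Proof of Theorem \ref{th:main}]
It suffices to work near $\rho_0$. Let $u\in C^\infty(\T)$ satisfy $|\nabla u|\le\lambda/2$, and let $|\rho-\rho_0|\le\lambda/2$. Then $p=\rho+\nabla u$ takes values in $\cC$. Let $\nabla\sigma$ denote a Borel selection of $\partial\sigma$, and set $\xi(x)=\nabla\sigma(p(x))$. Constants $C$ may depend on $u$, but not on $\rho$ or on the parameters $\eps,\omega$ below.

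Let $1/\eps$ be a large integer, and partition $\T$ into cubes $Q$ of side $\eps$. We write $3Q$ and $5Q$ for their concentric dilates. Let $\eta_\eps$ be an even nonnegative mollifier supported in the ball of radius $\eps$. Put
$$
\xi_\eps=\eta_\eps*\xi,\qquad w_Q=\sup_Q|\dv\xi_\eps|,\qquad\Lambda(\rho)=\sum_Q|Q|\,w_Q .
$$
If $x_Q$ is the center of $Q$, then $w_Q\le C\eps^{-d-1}\int_{3Q}|\xi(y)-\xi(x_Q)|\,dy$. Now $\nabla\sigma$ is locally bounded and locally of bounded variation, and $\nabla u$ varies by $O(\eps)$ on $3Q$. Therefore
\begin{equation}\label{eq:w}
w_Q\le C/\eps,\qquad\int_{|\rho-\rho_0|\le\lambda/2}\Lambda(\rho)\,d\rho\le C .
\end{equation}

Start the process $h_s$ from the measure of Lemma \ref{lem:var}(a), and run it up to time
$$T=tN,\qquad t=\eps^{3/2}.$$
Initially we have
\begin{equation}\label{eq:init}
|\varphi_0(y)-\varphi_0(x)|\le\kappa|y-x|/8+o(N),
\end{equation}
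so $\Delta^\pm(\tau_xh_0)=o(N)$ uniformly in $x$. Lemma \ref{lem:env} then gives $|\E[h_s(x)-h_0(x)]|\le C_1s+o(N)$. By the Lipschitz bound, along a subsequence $N^{-1}\E[h_T-h_0](\lfloor Nx\rfloor)$ converges uniformly to a Lipschitz function $g(x)$.

Let $\bar\nu_N=T^{-1}\int_0^T\nu^s\,ds$, let $(\mu_x)$ be its local limit along a further subsequence, and set
$$
\cE(x)=\int\eta_\eps(x-y)\,e(\mu_x;p(y),\xi(y))\,dy\ge0 .
$$
We make two claims, proved below. The first is that
\begin{equation}\label{eq:c1}
\int g\,\dv\xi_\eps\,dx\ge-C\eps^2,\qquad\int\cE\,dx\le C\eps^2+Ct\Lambda(\rho).
\end{equation}
The second is that for each $\omega>0$ there is $A$ such that, for all small $\eps$, uniformly in $\rho$ and $Q$,
\begin{equation}\label{eq:c2}
\int_Q\Big|\frac gt-v(p)\Big|\,dx\le C\omega|Q|+A\int_{5Q}\cE\,dx .
\end{equation}

Multiply \eqref{eq:c2} by $w_Q$, sum over $Q$, and use \eqref{eq:w} and \eqref{eq:c1}. We get
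$$
\int v(p)\,\dv\xi_\eps\,dx\ge-C\eps^{1/2}-C\omega\Lambda(\rho)-CA\big(\eps+\eps^{1/2}\Lambda(\rho)\big).
$$
Integrate this against a smooth $\theta(\rho)\ge0$ supported in $|\rho-\rho_0|<\lambda/2$. Let $\eps\to0$ and then $\omega\to0$. By \eqref{eq:w} the right side tends to zero.

For the left side, regard $\xi$ as a function of $(x,\rho)$. Then $\dv_x\xi$ is the image of the measure $\sum_{i,j}u_{ij}(x)\,dx\,\sigma_{ij}(dr)$ under $(x,r)\mapsto(x,r-\nabla u(x))$, as one sees by mollifying $\sigma$. The function $\theta(\rho)v(\rho+\nabla u(x))$ is continuous, so we can pass to the limit:
\begin{equation}\label{eq:ineq}
\sum_{i,j}\int_\T M_{ij}(\nabla u)\,u_{ij}\,dx\ge0,\qquad M_{ij}(z):=\int\theta(r-z)\,v(r)\,\sigma_{ij}(dr).
\end{equation}
The matrix $M$ is smooth near $z=0$.

Take $u=\delta\psi$ with $\delta$ small, and expand \eqref{eq:ineq} in $\delta$. The terms of order $\delta$ and $\delta^2$ vanish, because $\int\psi_{ij}=\int\psi_k\psi_{ij}=0$. Since $\delta$ can have either sign, the cubic term vanishes too:
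$$
\sum_{i,j,k,l}\partial_k\partial_lM_{ij}(0)\int\psi_k\psi_l\psi_{ij}\,dx=0 .
$$
Let $a,b\in\Z^d$ be linearly independent, let $c=-a-b$, and choose
$$\psi(x)=\cos(2\pi a\cdot x)+\cos(2\pi b\cdot x)+\cos(2\pi c\cdot x).$$
The only triples of frequencies with sum zero are the permutations of $\pm(a,b,c)$. Writing $M_{ab}=a\cdot Mb$, we find at $z=0$
$$
0=\partial_a\partial_bM_{cc}+\partial_b\partial_cM_{aa}+\partial_c\partial_aM_{bb}=2\partial_a\partial_bM_{ab}-\partial_a^2M_{bb}-\partial_b^2M_{aa}.
$$
This is \eqref{eq:main} tested against $\theta$. It extends to real $a,b$ by homogeneity and continuity. Every test function is a difference of nonnegative ones, so the theorem follows from the two claims.
\end{proof}

\begin{proof}[Proof of \eqref{eq:c1}]
Let $\nu_N'$ be either $\nu^T$ or $\bar\nu_N$, with local limit $(\mu'_x)$. Let $g'$ be the corresponding limit of the rescaled mean displacement. Then $|g'|\le C_1t$, and $\slope(\mu'_x)=p(x)+\nabla g'(x)$ for almost every $x$. By \eqref{eq:H}, convexity of $\cF_N$ and Lemma \ref{lem:var}, we have $\int\cF(\mu'_x)\le\int\sigma(p)$. Hence
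\begin{align*}
0&\le\iint\eta_\eps(x-y)\,e(\mu'_x;p(y),\xi(y))\,dx\,dy\\
&\le\int(\xi-\xi_\eps)\cdot p-\int\xi_\eps\cdot\nabla g'
=\int\xi\cdot(p-\eta_\eps*p)+\int g'\,\dv\xi_\eps .
\end{align*}
As $\eta_\eps$ is even and $p$ is smooth, $p-\eta_\eps*p=O(\eps^2)$. The two choices of $\nu'_N$ give the two inequalities.
\end{proof}

\begin{proof}[Proof of \eqref{eq:c2}]
We first exclude large scales. The exponential bound in Lemma \ref{lem:env} gives, for $s\le T$ and $y\in\T_N$,
$$
\mathbb P\big(|h_s(y)-h_0(y)|>(C_1+1)T\big)\le e^{-T+o(N)}.
$$
Take a union bound over $y$, and use \eqref{eq:init} and $t\ll\eps$. With $\bar\nu_N$-probability $1-o(1)$, we have $|\varphi(y)-\varphi(x)|\le\kappa|y-x|/4$ whenever $|y-x|>\eps N$. On this event, Lemma \ref{lem:reg} shows that $\Delta^\pm(\tau_xh)\le K-1$ at every $x$ that is regular up to scale $\eps N$. The maximal inequality then yields
\begin{equation}\label{eq:max}
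\limsup_{N\to\infty}N^{-d}\sum_{x\in NQ}\bar\nu_N\big(\Delta^\pm\circ\tau_x>K-1\big)\le C\int_{5Q}\mu_x(B_k)\,dx .
\end{equation}

Next, integrate \eqref{eq:env} at the site $x$ over $[0,T]$. Since $\Delta^+\ge0$, and $\Delta^+(\tau_xh_0)=o(N)$,
$$
T^{-1}\E[h_T(x)-h_0(x)]\le\bar\nu_N(f^+_\alpha\circ\tau_x)+C_{R'}\,\bar\nu_N(\Delta^+\circ\tau_x>K-1)+o(1).
$$
Sum over $x\in ND$, where $D\subset Q$ is a finite union of boxes, and use \eqref{eq:max}. Together with the symmetric lower bound, this gives
\begin{equation}\label{eq:two}
\int_D\mu_x(f^-_\alpha)-C\int_{5Q}\mu_x(f^0_\alpha)\le\int_D\frac gt\le\int_D\mu_x(f^+_\alpha)+C\int_{5Q}\mu_x(f^0_\alpha).
\end{equation}
By approximation, \eqref{eq:two} holds for all Borel $D\subset Q$.

By Lemma \ref{lem:v} and compactness of $\cC$, there is a finite set of pairs $\alpha$ such that, for small $\eps$, each $Q$ has one for which \eqref{eq:alpha} holds throughout $p(5Q)$. Let $f$ be one of the finitely many corresponding functions $f_\alpha^\pm,f^0_\alpha$. Apply Lemma \ref{lem:stab} at the slope $p(y)$, and average against $\eta_\eps(x-y)$. For small $\eps$ we obtain
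$$
|\mu_x(f)-\mu_{p(x)}(f)|\le2\omega+A\,\cE(x).
$$
Insert this in \eqref{eq:two}, first with $D=\{g/t>v(p)\}\cap Q$ and then with $D=\{g/t<v(p)\}\cap Q$. After enlarging $A$, this is \eqref{eq:c2}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If either $v$ or $\sigma$ is smooth, the Leibniz rule turns the left side of \eqref{eq:main} into
\begin{equation}\label{eq:strong}
v_{aa}\sigma_{bb}+v_{bb}\sigma_{aa}-2v_{ab}\sigma_{ab},
\end{equation}
because the terms with third and fourth derivatives of $\sigma$ cancel.

(i) Suppose that $\pm v-c|\rho|^2/2$ is convex on a ball, with $c>0$. Take $a=e_1$, $b=e_2$ and a test function $\theta\ge0$ in the ball. For mollifications of $\pm v$, the integral of \eqref{eq:strong} against $\theta$ is at least $c\int\theta\,(\sigma_{11}+\sigma_{22})$. These mollifications converge uniformly, so \eqref{eq:main} gives $\sigma_{11}=\sigma_{22}=0$ on the ball. This contradicts strict convexity.

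(ii) The distribution \eqref{eq:strong} vanishes and is polynomial in $a,b$, so we may substitute smooth vector fields for $a$ and $b$. For a frame $a_1,\dots,a_d$ orthonormal with respect to $D^2\sigma$, we get
$$D^2v(a_i,a_i)+D^2v(a_j,a_j)=0\qquad(i\ne j).$$
Summing gives the trace equation, and $v$ is smooth by elliptic regularity. If $d=2$, a trace-free symmetric matrix is zero or has negative determinant. If $d\ge3$, the relations force $D^2v(a_i,a_i)=0$ in every such frame.
\end{proof}

The unbounded pushes in Definition \ref{def:dyn} cannot be dispensed with.

\begin{Proposition}
Assume (P) and (G). If the sets $A_j(h)$ all lie in a fixed ball, then $v\equiv0$ on $\cO$.
\end{Proposition}
\begin{proof}
Construct the process by thinning Poisson clocks of constant rate, and start it from $\pi_N$. Condition on the event that the boundedly many clocks able to move the origin stay silent up to time $N$. This event has probability at least $e^{-CN}$. At each time $s\le N$, the conditioned law thus has density at most $e^{CN}$ with respect to $\pi_N$. Since $d\ge2$, its free energy is at most $N^d\sigma(\rho)+o(N^d)$.

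Repeat the proof of \eqref{eq:c1} with $u=0$ and $t=1$. Now $\xi$ is constant, so the excess vanishes. Hence the final law and the time-averaged law both have local limit $\mu_\rho$. The first fact gives $\nabla g=0$. The second gives $g=v(\rho)$, since $b^\pm$ are continuous. But $g(0)=0$.
\end{proof}

\section{Non-Gibbsianness of cube stacking}\label{sec:cube}

Identify unit cubes with points of $\Z^{d+1}$, ordered coordinatewise. A \emph{stack} is a nonempty proper down-set $I\subset\Z^{d+1}$. The formula
$$h(x)=\min\{k:(k-x_1,\dots,k-x_d,k)\notin I\}$$
identifies stacks with height functions for $V=\Z^d$ and $\ell(x,y)=\max(0,y_1-x_1,\dots,y_d-x_d)$. Here $\cP$ is a simplex, and $d=2$ corresponds to lozenge tilings. Minimal cubes of the complement of $I$ are called \emph{addable}, and maximal cubes of $I$ \emph{removable}.

In the cube-stacking dynamics, addable cubes are added at rate $c_+\ge0$ and removable cubes are removed at rate $c_-\ge0$. A measure $\mu$ on $\Omega$ is stationary if $\mu(\cL f)=0$ for all local $f$. Ergodic measures with slope on $\partial\cP$ are \emph{frozen}: almost surely no cube is addable or removable.

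Call $\mu\in\mathcal M$ \emph{quasilocal} if there is a continuous function $r>0$, on the compact set of $h\in\Omega$ that can be lowered at $0$, such that for all bounded measurable $F$
\begin{equation}\label{eq:dlr}
\mu\big(F(h);\ h\text{ can be raised at }0\big)=\mu\big(r(h)F(h-\one_{\{0\}});\ h\text{ can be lowered at }0\big).
\end{equation}
Every translation invariant Gibbs measure for a translation invariant, absolutely summable interaction has this property, with $r$ the ratio of Boltzmann weights.

\begin{Theorem}\label{th:cube}
Let $d\ge2$ and $c_+\ne c_-$. Let $\mu\in\mathcal M$ be stationary for cube stacking, and suppose that a positive fraction of its ergodic components have slope in the interior of $\cP$. Then $\mu$ is not quasilocal.
\end{Theorem}

\begin{Remark}
Both conditions are needed. For $d=1$ the dynamics is ASEP, which preserves Bernoulli measures. For $c_+=c_-$ the uniform Gibbs measures are reversible.
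\end{Remark}

\begin{proof}[Proof of Theorem \ref{th:cube}]
Suppose that $\mu$ is quasilocal. The reflection $I\mapsto\{-z:z\notin I\}$ exchanges $c_+$ and $c_-$, so we may assume $c_+<c_-$.

Let $\hat\mu$ be the $\sigma$-finite measure on stacks obtained from $\mu$ by giving $h(0)$ the counting measure. For a removable cube $z$, let $r_z(I)$ be the value of $r$ at the configuration seen from $z$. By \eqref{eq:dlr}, removing $z$ multiplies $\hat\mu$ by $r_z$.

A \emph{partition} is a finite down-set $\gamma$ of $\N^{d+1}$, where $\N=\{0,1,\dots\}$. It defines the stack $I_\gamma=(\Z^{d+1}\setminus\N^{d+1})\cup\gamma$, whose addable and removable cubes form finite sets $\mathrm{add}(\gamma)$ and $\mathrm{rem}(\gamma)$. Following \cite{CT}, introduce the exit rate and the weighted entrance rate
\begin{align*}
S_1(\gamma)&=c_+|\mathrm{add}(\gamma)|+c_-|\mathrm{rem}(\gamma)|,\\
S_2(\gamma)&=c_+\sum_{x\in\mathrm{rem}(\gamma)}r_x(I_\gamma)+c_-\sum_{y\in\mathrm{add}(\gamma)}\frac1{r_y(I_{\gamma\cup\{y\}})} .
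\end{align*}
We claim (the proof is below) that there is a positive function $W$ on partitions such that
\begin{equation}\label{eq:S}
r_x(I_\gamma)=\frac{W(\gamma\setminus\{x\})}{W(\gamma)},\qquad\text{and that}\qquad S_2-S_1\text{ does not depend on }\gamma .
\end{equation}

Let $\beta=(S_2-S_1)(\emptyset)$. This is the contribution of an addable cube in a perfect concave corner. Let $\beta'=c_+r_0(-\N^{d+1})-c_-$ be the contribution of a removable cube at a perfect convex corner. Consider the box and the L-shaped prism
$$
\gamma_1=[0,n)^{d+1},\qquad\gamma_2=\big([0,2n)\times[0,n)\ \cup\ [0,n)\times[0,2n)\big)\times[0,n)^{d-1}.
$$
The box has one removable and $d+1$ addable cubes. The prism has two removable and $d+2$ addable cubes. Within distance of order $n$ from any of these cubes, the stack is a perfect corner. Letting $n\to\infty$, continuity of $r$ and \eqref{eq:S} give
$$
\beta'+(d+1)\beta=\beta,\qquad2\beta'+(d+2)\beta=\beta .
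$$
Thus $(d-1)\beta=0$, so $\beta=\beta'=0$. If $c_+=0$, then $\beta'=-c_-\neq 0$ and the proof is complete.

Now let $c_+>0$. Since $S_2=S_1$, the measure $W$ is invariant for cube stacking on partitions. That chain is irreducible, and reversible for $(c_+/c_-)^{|\gamma|}$. A partition of size $n$ has $O(n^{d/(d+1)})$ maximal cubes: at most $n/k$ of them have a given coordinate $\ge k$, and at most $k^d$ lie in $[0,k)^{d+1}$. So there are $e^{o(n)}$ partitions of size $n$, and each has exit rate $O(n+1)$. The jump chain is therefore positive recurrent, and its invariant measure is unique up to a factor. Hence $W(\gamma)\propto(c_+/c_-)^{|\gamma|}$. Every finite pattern occurs in some $I_\gamma$, so by continuity
$$r\equiv c_-/c_+>1 .$$

To see that this is impossible, let $O_n=(-n,\dots,-n)+\N^{d+1}$. By \eqref{eq:lln} and \eqref{eq:slack}, there are $C$ and a set $\mathcal G$ of stacks with $h(0)=0$ and $\hat\mu(\mathcal G)>0$, such that deleting $I\cap O_n$ changes $h$ only on $|x|\le Cn$, for every $n\ge1$. This deletion removes at least $n^{d+1}$ cubes. It leads into $\{h(0)=-n\}$, a set of $\hat\mu$-measure one. Split $\mathcal G$ into $e^{O(n^d)}$ classes according to the heights on $|x|\le Cn$. On each class the deletion is a fixed sequence of removals, so
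$$\hat\mu(\mathcal G)\le e^{O(n^d)}(c_+/c_-)^{n^{d+1}}\to0,$$
a contradiction.
\end{proof}

\begin{proof}[Proof of \eqref{eq:S}]
For $i=1,\dots,d+1$, let $z_i$ be the cube whose $i$th coordinate is $-1$ and whose other coordinates equal $R$. For $R$ large, set
$$
E_R(\gamma)=\{I:\ z_1,\dots,z_{d+1}\in I,\ \ I\cap\N^{d+1}=\gamma\}.
$$
On this event $I$ agrees with $I_\gamma$ on $(-\infty,R]^{d+1}$. The event depends on finitely many cubes and fixes $h(0)$. Summing its indicator over vertical shifts therefore gives a local function on $\Omega$. Consequently $\hat\mu(E_R(\gamma))\le1$ and $\hat\mu(\cL\one_{E_R(\gamma)})=0$.

We check that $\hat\mu(E_R(\gamma))>0$. If $I$ has an asymptotic slope in the interior of $\cP$, then by \eqref{eq:slack} the sets $I\cap\N^{d+1}$ and $\{z\le z_i\}\setminus I$ are finite. So $I$ can be brought into $E_R(\gamma)$ by finitely many single-cube moves. There are countably many such sequences of moves, and each is nonsingular for $\hat\mu$. Positivity follows.

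The moves that leave $E_R(\gamma)$ are the addition of a cube of $\mathrm{add}(\gamma)$, the removal of a cube of $\mathrm{rem}(\gamma)$, and the removal of some $z_i$. The first two kinds are always possible. The moves that enter $E_R(\gamma)$ are their reverses. Use \eqref{eq:dlr} to write the entrance flux as an integral over $E_R(\gamma)$, and divide by $\hat\mu(E_R(\gamma))$. By uniform continuity of $r$, as $R\to\infty$,
\begin{equation}\label{eq:bal}
(S_2-S_1)(\gamma)=-\hat\mu\big(\Phi_R\,\big|\,E_R(\gamma)\big)+o(1),
\end{equation}
where
$$
\Phi_R(I)=\sum_{i:\ z_i\text{ removable}}\big(c_+r_{z_i}(I)-c_-\big).
$$
The function $\Phi_R$ has at most $d+1$ terms, so it is bounded uniformly in $R$.

Now make an elementary move. For $x\in\mathrm{rem}(\gamma)$, removal of $x$ is a bijection from $E_R(\gamma)$ to $E_R(\gamma\setminus\{x\})$. It multiplies $\hat\mu$ by $r_x(I_\gamma)+o(1)$, uniformly on $E_R(\gamma)$. It changes $\Phi_R$ by $o(1)$, because the columns of the $z_i$ are at distance of order $R$ from that of $x$. So the right side of \eqref{eq:bal} is the same for $\gamma$ and $\gamma\setminus\{x\}$, up to $o(1)$. Since every partition can be emptied one cube at a time, $S_2-S_1$ is constant. The same bijections show that
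$$W(\gamma)=\lim_{R\to\infty}\hat\mu(E_R(\gamma))/\hat\mu(E_R(\emptyset))$$
exists and has the stated ratios.
\end{proof}

\end{document}
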